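\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage{mathtools}
\usepackage{enumitem}
\usepackage{hyperref}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newtheoremstyle{TheoremNum}{7pt}{7pt}{\itshape}{}{\bfseries}{.}{ }{\thmname{#1}\thmnote{ \bfseries #3}}
\theoremstyle{TheoremNum}
\newtheorem{thmn}{Theorem}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\OO}{\mathcal{O}}

\begin{document}

\title{Universal Inequalities for the Hodge Numbers of Threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove three linear inequalities that hold for the Hodge numbers of every smooth complex projective threefold and do not follow from the hard Lefschetz theorem. One of them is $3h^{2,0}\le 3h^{1,1}+4h^{3,0}-3$. Together with the Lefschetz conditions, two of them generate all universal linear inequalities among $h^{1,0}$, $h^{2,0}$, $h^{1,1}$ and $h^{3,0}$. In dimension three, this solves the linear case of a problem of Schreieder for four of the five independent Hodge numbers. The constant $4/3$ is forced by universal abelian surfaces over Shimura curves, which we show determine an edge of the convex hull of all Hodge diamonds of threefolds.
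\end{abstract}
\maketitle

\section{Introduction}

Let $X$ be a smooth complex projective threefold. Its Hodge diamond is determined by the vector of primitive Hodge numbers
\[v(X)\coloneqq\left(h^{1,0},\ h^{2,0},\ h^{1,1}-1,\ h^{3,0},\ h^{2,1}-h^{1,0}\right)\in\ZZ^5.\]
By the hard Lefschetz theorem, the entries of $v(X)$ are non-negative. These inequalities, and their analogues in other dimensions, are the \emph{Lefschetz conditions}. A basic part of the construction problem of Koll\'ar and Simpson \cite{Sim04} is to decide what other inequalities hold for all varieties of a given dimension. For surfaces there is one, namely $h^{1,1}>h^{2,0}$, which comes from the Bogomolov--Miyaoka--Yau inequality.

In higher dimensions, the general results so far say that various kinds of constraints do not exist. Apart from the Hodge symmetries, there are no universal congruences or polynomial relations \cite{KS13,PS19}. Schreieder \cite{Sch15} proved that in dimension at least three no single Hodge number bounds another one linearly, except for trivial reasons. He also proved that a universal inequality which avoids either the middle row or the middle column of the diamond follows from the Lefschetz conditions. He left open the problem of determining all universal inequalities in a fixed dimension \cite[Section 1.3]{Sch15}. Further inequalities are known under additional hypotheses, for instance when $h^{1,1}=1$ \cite[Section 1.4]{Sch15}, for certain minimal threefolds \cite{CL01}, and for irregular varieties without irregular fibrations \cite{LP10}. To our knowledge, no universal linear inequality beyond the Lefschetz conditions has been recorded in any dimension greater than two. Our first result gives three.

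\begin{thmn}[\ref{ineq}]
The Hodge numbers of every smooth complex projective threefold satisfy
\[h^{2,0}\ \le\ h^{1,1}-1+h^{3,0}+\min\left\{h^{1,0},\ \ \frac{h^{3,0}}{3},\ \ \frac{h^{2,1}-h^{1,0}}{2}\right\}.\]
\end{thmn}

In particular $h^{1,1}$ and $h^{3,0}$ together bound $h^{2,0}$, although by Schreieder's theorem neither gives a linear bound by itself. Our main result is that, if $h^{2,1}$ is left aside, this list is complete.

\begin{thmn}[\ref{complete}]
An affine-linear inequality in $h^{1,0}$, $h^{2,0}$, $h^{1,1}$ and $h^{3,0}$ holds for all smooth complex projective threefolds if and only if it is a consequence of the Lefschetz conditions and the two inequalities
\[h^{2,0}\le h^{1,1}-1+h^{3,0}+h^{1,0}\qquad\text{and}\qquad h^{2,0}\le h^{1,1}-1+\tfrac43\,h^{3,0}.\]
\end{thmn}

Both theorems hold verbatim for compact K\"ahler threefolds, since every such threefold deforms to a projective one \cite{Lin}. We do not classify the inequalities that involve $h^{2,1}$. The third inequality of Theorem \ref{ineq} shows that new ones do occur, and we describe what remains open at the end of Section \ref{optimal}.

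Two of the families that make these inequalities sharp are relatives of Shioda's elliptic modular surfaces \cite{Shi72}. The first is fibered over Schreieder's cyclic quotients of self-products of hyperelliptic curves. Flapan \cite{Fla} showed that the minimal resolutions of these quotients are elliptic modular when the order of the group is $3^c$ with $c\ge 2$. The second family consists of Kuga's threefolds, in which the universal elliptic curve over a modular curve is replaced by the universal abelian surface over a compact Shimura curve. We prove in Theorem \ref{edge} that Kuga's threefolds are asymptotically extremal among all threefolds.

The paper is arranged as follows. Section \ref{construction} constructs the extremal families. In Section \ref{ruled} we show that a uniruled threefold inherits the entire second cohomology of the minimal surface over which it is ruled, which settles the uniruled case. Section \ref{euler} bounds $\chi(\OO_X)$ for the remaining threefolds, and Section \ref{albanese} estimates the contribution of the Albanese map to each Hodge number. These estimates are combined in Section \ref{proofsection} to give Theorem \ref{ineq}. Section \ref{optimal} contains the proof of Theorem \ref{complete}.

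\section{Construction of the Extremal Threefolds}\label{construction}

We work over $\CC$. Unless singularities are mentioned, curves, surfaces and threefolds are smooth, connected and projective.

\begin{defn}
Let $\mathcal{P}\subset\RR^5$ be the closed convex hull of the vectors $v(X)$, as $X$ runs over all threefolds. A vector $r\in\RR^5$ is an \emph{asymptotic direction} if there are threefolds $X_n$ and real numbers $t_n\to\infty$ such that $v(X_n)/t_n\to r$.
\end{defn}

Since $v(\PP^3)=0$, the set $\mathcal P$ contains the segment from $0$ to each $v(X)$. It therefore contains the ray through each asymptotic direction. By convexity, it contains the cone spanned by these rays.

\subsection{Elementary Families}\label{elementary}
Let $e_1,\dots,e_5$ be the standard basis of $\RR^5$. If $C$ is a curve of genus $g$, then $v(C\times\PP^2)=(g,0,1,0,0)$. The blow-up of $\PP^3$ in $n$ points has vector $(0,0,n,0,0)$, and the blow-up of $\PP^3$ along a curve of genus $g$ has vector $(0,0,1,0,g)$. Thus $e_1$, $e_3$ and $e_5$ are asymptotic directions. We will also use hypersurfaces of degree $d$ in $\PP^4$, for which the first four entries of $v$ are $\left(0,0,0,\binom{d-1}{4}\right)$.

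By a theorem of Roulleau and Urz\'ua \cite{RU15}, the ratios $c_1^2/c_2$ of simply connected minimal surfaces of general type are dense in $[2,3]$. Choose such surfaces $S_n$ whose ratios are distinct and tend to $3$. Only finitely many ratios occur for each value of $\chi(\OO)$, so $\chi(\OO_{S_n})\to\infty$. By Noether's formula $c_2(S_n)/\chi(\OO_{S_n})\to3$. Since $h^{1,1}(S_n)=c_2(S_n)-2\chi(\OO_{S_n})$, it follows that $h^{1,1}(S_n)/p_g(S_n)\to1$. We have
\[v(S_n\times\PP^1)=\left(0,\,p_g(S_n),\,h^{1,1}(S_n),\,0,\,0\right),\]
and so we obtain the asymptotic direction
\[r_1\coloneqq(0,1,1,0,0).\]

\subsection{The Threefolds $T_g$}\label{Tg}
Let $C_g$ be the curve of genus $g\ge 2$ with affine equation $y^2=x^{2g+1}+1$. Let $\zeta$ be a primitive $(2g+1)$-th root of unity and put $\psi(x,y)=(\zeta x,y)$. The surfaces of \cite{Sch15,Fla} are resolutions of $(C_g\times C_g)/\langle\psi^{-1}\times\psi\rangle$. Instead of resolving this quotient, we use the classical device of making the action free by means of an elliptic factor. Choose an elliptic curve $E$ with a translation $\tau$ of order $2g+1$, and set
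\[T_g\coloneqq(C_g\times C_g\times E)/\langle\psi^{-1}\times\psi\times\tau\rangle.\]

\begin{prop}\label{Tghodge}
We have $v(T_g)=(1,\,g,\,2,\,g,\,g+1)$.
\end{prop}

\begin{proof}
The action is free, and $\tau$ acts trivially on cohomology. Hence $T_g$ is smooth and $H^*(T_g)=I^*\otimes H^*(E)$, where $I^*$ is the invariant part of $H^*(C_g\times C_g)$.

The forms $\omega_i=x^{i-1}dx/y$ with $1\le i\le g$ are a basis of $H^{1,0}(C_g)$, and $\psi^*\omega_i=\zeta^i\omega_i$. Thus $I^1=I^3=0$, and $I^{2,0}$ has basis $\omega_i\otimes\omega_i$. The class $\omega_i\otimes\overline{\omega}_j$ has eigenvalue $\zeta^{-i-j}\neq1$, so $I^{1,1}$ is spanned by the two fiber classes. The K\"unneth formula gives $h^{1,0}=1$, $h^{2,0}=h^{3,0}=g$, $h^{1,1}=3$ and $h^{2,1}=g+2$.
\end{proof}

This yields the asymptotic direction
\[r_2\coloneqq(0,1,0,1,1).\]

\subsection{Kuga's Threefolds $A_\Gamma$}\label{kuga}
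Let $\Lambda$ be a maximal order in an indefinite division quaternion algebra over $\QQ$. Let $\Gamma$ be a torsion-free subgroup of finite index in the group of elements of $\Lambda$ of reduced norm one. After identifying $\Lambda\otimes\RR$ with $M_2(\RR)$, the group $\Gamma$ acts freely on the upper half-plane $\mathcal H$. The quotient $B_\Gamma$ is a compact curve of some genus $g\ge2$, and $g$ tends to infinity with the index of $\Gamma$. The abelian surfaces $\CC^2/\Lambda\binom{z}{1}$, for $z\in\mathcal H$, descend to a smooth projective family $\varphi\colon A_\Gamma\to B_\Gamma$ \cite{KuS65}. Its Hodge numbers are classical.

\begin{prop}\label{kugahodge}
We have $v(A_\Gamma)=(g,\ 4(g-1),\ 3,\ 3(g-1),\ 2g)$.
\end{prop}

\begin{proof}
Let $\mathbb L$ be the variation of Hodge structure of weight one on $B_\Gamma$ defined by the standard representation of $SL(2,\RR)$. Then
\[R^1\varphi_*\CC=\mathbb L^{\oplus2},\qquad R^2\varphi_*\CC=\textstyle\bigwedge^2(\mathbb L^{\oplus 2})=\mathrm{Sym}^2\mathbb L\oplus\CC(-1)^{\oplus3},\qquad R^3\varphi_*\CC=\mathbb L(-1)^{\oplus2}.\]
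For $k\ge1$ the local system $\mathrm{Sym}^k\mathbb L$ has cohomology only in degree one, of dimension $(k+1)(2g-2)$. By the Eichler--Shimura isomorphism, this cohomology has only the Hodge types $(k+1,0)$ and $(0,k+1)$ \cite[Section 12]{Zuc79}. The Leray spectral sequence degenerates and is compatible with Hodge structures. Hence $h^{1,0}=g$, $h^{2,0}=4(g-1)$, $h^{1,1}=1+3$, $h^{3,0}=3(g-1)$ and $h^{2,1}=3g$.
\end{proof}

This yields the asymptotic direction
\[r_3\coloneqq(1,4,0,3,2).\]

\section{The Rational Quotient of a Uniruled Threefold}\label{ruled}

We first record the form in which we use the Bogomolov--Miyaoka--Yau inequality. Let $S$ be a surface which is not uniruled. Its minimal model satisfies $0\le K^2\le 9\chi(\OO_S)$ \cite{BHPV}, so Noether's formula gives $c_2(S)\ge3\chi(\OO_S)\ge0$. In terms of Hodge numbers, the first of these inequalities reads
\begin{equation}\label{bmy}
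h^{1,1}(S)\ge p_g(S)+q(S)+1.
\end{equation}

Now let $X$ be a uniruled threefold. Holomorphic forms on $X$ are pulled back from the base of its maximal rationally connected fibration \cite[IV.3, IV.5]{Kol96}, and this base is not uniruled \cite{GHS03}. If the base has dimension at most one, then $h^{2,0}(X)=0$. We therefore assume that it is a surface, and we let $Z$ be its minimal model.

The rational map $f\colon X\dashrightarrow Z$ restricts to a smooth proper morphism $X^\circ\to Z^\circ$ between dense open subsets, with fibers $\PP^1$. Choose a threefold $W$ and a birational morphism $\mu\colon W\to X$ such that $\mu$ is an isomorphism over $X^\circ$ and $\pi\coloneqq f\circ\mu$ is a morphism. Then $\pi^{-1}(Z^\circ)=X^\circ$, so no $\mu$-exceptional divisor dominates $Z$.

A priori, all the divisors of $W$ lying over some curve of $Z$ could be contracted by $\mu$. The next lemma rules this out.

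\begin{lem}\label{dominate}
For every irreducible, possibly singular, curve $E\subset Z$, there is a prime divisor in $W$ which maps onto $E$ and is not $\mu$-exceptional.
\end{lem}

\begin{proof}
Let $C\subset Z$ be a general very ample curve. The surface $\pi^{-1}(C)$ is ruled over $C$, so it has a section by Tsen's theorem. Over a point of $C\cap E$, this section meets $\pi^*E$ with multiplicity one. Since $C$ is general, it follows that $\pi^*E$ has a component $D$ of multiplicity one with $\pi(D)=E$. At a general point $w\in D$, the map $\pi$ is then a submersion.

Some multiple $mK_Z$ with $m>0$ is basepoint free, so we may choose $\sigma\in H^0(Z,mK_Z)$ which does not vanish at $\pi(w)$. The section $\pi^*\sigma$ of $(\Omega^2_W)^{\otimes m}$ does not vanish at $w$. By Hartogs' theorem we have $\pi^*\sigma=\mu^*\sigma_X$ for a global section $\sigma_X$ of $(\Omega_X^2)^{\otimes m}$. Hence $\sigma_X$ does not vanish at $x\coloneqq\mu(w)$. We will deduce that $f$ is holomorphic and submersive at $x$.

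The value of $\sigma_X$ at each point of $X^\circ$ is the $m$-th tensor power of a two-form. By continuity, the same is true at every point of $X$. Taking $m$-th tensor powers of non-zero vectors is an unramified covering onto its image. So on a small ball $U$ around $x$ we may write $\sigma_X=\eta^{\otimes m}$, where $\eta$ is a nowhere vanishing holomorphic two-form. On $U\cap X^\circ$ the form $\eta$ is locally pulled back from the surface $Z$, and therefore $d\eta=0$. By Darboux's theorem, after shrinking $U$ there is a submersion $\kappa=(u_1,u_2)\colon U\to\CC^2$ with $\eta=du_1\wedge du_2$.

Near $w$, the form $\mu^*\eta$ is an $m$-th root of $\pi^*\sigma$, so it is the pullback of a local generator of $K_Z$. Thus $\kappa\circ\mu$ and $\pi$ are both submersions near $w$, and their differentials have the same kernel, namely the kernel of $\mu^*\eta$. It follows that $\pi=\phi\circ\kappa\circ\mu$ near $w$, for a local biholomorphism
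\[\phi\colon(\CC^2,\kappa(x))\to(Z,\pi(w)).\]
Shrink $U$ to a ball on which $\phi\circ\kappa$ is defined. The maps $f$ and $\phi\circ\kappa$ agree on a non-empty open subset of the connected manifold $U\cap X^\circ$, and hence on all of it.

So $f$ extends to a submersion near $x$, with $f(x)\in E$. The preimage of $E$ is then a divisor near $x$ whose image contains a neighborhood of $f(x)$ in $E$. Its strict transform lies in a component of $\pi^{-1}(E)$ with the required properties.
\end{proof}

\begin{prop}\label{inject}
The map $\mu_*\pi^*\colon H^2(Z,\QQ)\to H^2(X,\QQ)$ is injective, and $h^{1,1}(X)\ge h^{1,1}(Z)+1$.
\end{prop}

\begin{proof}
Suppose that $\mu_*\pi^*\alpha=0$. Then $\pi^*\alpha$ is the class of a $\mu$-exceptional $\QQ$-divisor $G$. Since $\pi^*$ is an injective morphism of Hodge structures, $\alpha$ lies in $\mathrm{NS}(Z)_\QQ$.

Let $C$ be a general member of any very ample linear system on $Z$, and consider the fibered surface $S=\pi^{-1}(C)\to C$. The divisor $G|_S$ is supported on fibers and has degree zero on every component of every fiber. By Zariski's lemma, it is a rational combination of entire fibers.

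A fiber that meets $G$ lies over a point of $C\cap E$, where the curve $E$ is the image of a component of $G$. The divisor provided by Lemma \ref{dominate} meets this fiber in a curve. It meets the support of $G$ in only finitely many curves, so for general $C$ the fiber has a component outside the support of $G$. Therefore $G|_S=0$. If $H$ is ample on $W$ and $\ell$ is a general fiber of $\pi$, we obtain
\[(\alpha\cdot C)(H\cdot\ell)=G\cdot S\cdot H=0.\]
Very ample classes span $\mathrm{NS}(Z)_\QQ$, so $\alpha=0$.

Finally, $\ell$ is disjoint from the $\mu$-exceptional divisors. So every class in the image of $\mu_*\pi^*$ has degree zero on $\mu(\ell)$, and this image contains no ample class. The inequality follows.
\end{proof}

Proposition \ref{inject} is related to the theorem of Mori and Prokhorov that the base of a terminal conic bundle has Du Val singularities \cite{MP08}, although we have not used their classification. The analogous statement for elliptic fibers is false. Indeed, for $2g+1=3^c$ with $c\ge2$, the threefold $T_g$ has $h^{1,1}=3$ and maps rationally onto a minimal surface with $h^{1,1}=10(g+1)$ \cite{Fla}.

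\begin{cor}\label{uniruled}
Every uniruled threefold satisfies $h^{2,0}\le h^{1,1}-1$.
\end{cor}

\begin{proof}
This is clear if $h^{2,0}(X)=0$. Otherwise $h^{2,0}(X)=p_g(Z)$, and we apply Proposition \ref{inject} together with \eqref{bmy}.
\end{proof}

\section{The Holomorphic Euler Characteristic of $X$}\label{euler}

In this section and the next, $X$ is a threefold which is not uniruled. The minimal model program for $X$ ends with a $\QQ$-factorial terminal variety $Y$ on which $K_Y$ is nef \cite{KM98}. The singularities of $Y$ are isolated and rational, so $\chi(\OO_Y)=\chi(\OO_X)$. For a $\QQ$-divisor $D$ on $Y$, the number $c_2(Y)\cdot D$ is defined by pulling $D$ back to a resolution. Let $n_1,\dots,n_k$ be the indices of the cyclic quotient points in Reid's basket of $Y$. We use three known results.

\begin{thm}\label{known}
With this notation, the following hold.
\begin{enumerate}[label=\textup{(\alph*)}]
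\item \textup{\cite[Corollary 10.3]{Rei87}} We have $24\chi(\OO_Y)=-c_2(Y)\cdot K_Y+\sum_i\left(n_i-1/n_i\right)$.
\item \textup{\cite[Theorem 1.1]{Miy87}} We have $3c_2(Y)\cdot D\ge K_Y^2\cdot D$ for every nef $\QQ$-divisor $D$ on $Y$.
\item \textup{\cite[Proposition 3.3]{CZ14}} We have $\sum_i n_i\le2\rho(X)$, where $\rho(X)$ is the Picard number of $X$.
\end{enumerate}
\end{thm}

Part (c) rests on the depth invariant of Chen and Hacon \cite{CH11}. The sum $\sum n_i$ is at most twice the depth of $Y$. The depth of $X$ is zero, flips do not increase it, and each of the fewer than $\rho(X)$ divisorial contractions increases it by at most one.

Cascini and Tasin \cite{CT18} combined these three results to bound the volume of $X$ by its Betti numbers. The same combination gives our starting point.

\begin{prop}\label{chi}
We have $c_2(Y)\cdot K_Y\ge0$ and
\[h^{2,0}(X)\le h^{3,0}(X)+h^{1,0}(X)-1+\frac{h^{1,1}(X)}{12}-\frac{c_2(Y)\cdot K_Y}{24}.\]
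\end{prop}

\begin{proof}
The first claim follows from Theorem \ref{known}(b) with $D=K_Y$. The second follows from (a) and (c), since $\chi(\OO_X)=1-h^{1,0}+h^{2,0}-h^{3,0}$ and $\rho(X)\le h^{1,1}(X)$.
\end{proof}

\section{The Albanese Map of $X$}\label{albanese}

We now bound the term $h^{1,0}(X)$ in Proposition \ref{chi} by means of the other Hodge numbers. The main case is the one in which the Albanese image is a curve of genus at least two. The other cases are covered by the following standard consequence of the Castelnuovo--de Franchis theorem.

\begin{lem}\label{cdf}
If the Albanese image of $X$ is not a curve of genus at least two, then $h^{1,0}(X)\le\frac23h^{1,1}(X)$.
\end{lem}

\begin{proof}
Put $q=h^{1,0}(X)$. If $q=0$ there is nothing to prove. If $q=1$, then $X$ fibers over a curve and so $h^{1,1}\ge2$. We may therefore assume that the Albanese image has dimension at least two.

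Suppose that a one-form $\alpha\ne0$ satisfies $\alpha\wedge\beta=0$ for some one-form $\beta\notin\CC\alpha$. Then $\alpha$ is pulled back from a curve \cite{Cat91}. The forms pulled back from a given curve make up the $(1,0)$-part of a proper rational sub-Hodge structure of $H^1(X)$, and there are only countably many of these. So we may fix $\alpha\neq0$ such that $\alpha\wedge\beta=0$ only for $\beta\in\CC\alpha$. Consider the map
\[H^{0,1}(X)\oplus H^{1,0}(X)\to H^{1,1}(X),\qquad(\overline\beta,\delta)\mapsto\alpha\wedge\overline\beta+\delta\wedge\overline\alpha.\]

Let $(\overline\beta,\delta)$ lie in the kernel. Multiplying by $\alpha\wedge\overline\delta$ and by a K\"ahler class, and then integrating, gives $\alpha\wedge\delta=0$. Thus $\delta=t\alpha$ for some $t\in\CC$, and the class $\alpha\wedge\overline\epsilon$ vanishes, where $\overline\epsilon=\overline\beta+t\overline\alpha$. The same positivity argument shows that $\epsilon\in\CC\alpha$. Since the class of $\alpha\wedge\overline\alpha$ is non-zero, we get $\epsilon=0$. The kernel is therefore one-dimensional. As $q\ge 2$, we conclude that $h^{1,1}\ge2q-1\ge\frac32q$.
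\end{proof}

For the rest of this section, assume that the Albanese image is a curve $B$ of genus $g\ge2$. Then $B$ is smooth, $g=h^{1,0}(X)$, and the map $f\colon X\to B$ has connected fibers \cite[Proposition 9.19]{Uen75}. Let $F$ be a general fiber. It is a surface which is not uniruled. Let $j\colon B^\circ\to B$ be the inclusion of the open set over which $f$ is smooth.

\subsection{The Second Chern Class}
We first sharpen Proposition \ref{chi} by applying Miyaoka's inequality to the relative canonical divisor, in the spirit of \cite{Ohn92}.

\begin{prop}\label{refined}
We have
\[h^{2,0}(X)\le h^{3,0}(X)+\left(1-\tfrac34\chi(\OO_F)\right)(g-1)+\frac{h^{1,1}(X)}{12}.\]
\end{prop}

\begin{proof}
Since $Y$ has rational singularities, the Albanese map induces a morphism $f_Y\colon Y\to B$. Its general fiber $F_Y$ is smooth with nef canonical divisor, so it is the minimal model of $F$.

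We claim that $N\coloneqq K_Y-f_Y^*K_B$ is nef. By abundance \cite{Kaw92}, some positive multiple $mK_Y$ is Cartier and basepoint free. Hence $\OO_Y(mN)$ is a quotient of $f_Y^*f_{Y*}\OO_Y(mN)$. Since $Y$ is terminal, we have $f_{Y*}\OO_Y(mN)=f_*\omega_{X/B}^{\otimes m}$, and this vector bundle is nef \cite{Kaw82}. The claim follows.

Numerically $K_Y\equiv N+(2g-2)F_Y$, and $F_Y$ has trivial normal bundle. Therefore
\[K_Y^2\cdot N=N^3+2(2g-2)K_{F_Y}^2\ge2(2g-2)K_{F_Y}^2.\]
Theorem \ref{known}(b) with $D=N$ now gives
\[3c_2(Y)\cdot K_Y=3c_2(Y)\cdot N+3(2g-2)c_2(F_Y)\ge(2g-2)\left(2K_{F_Y}^2+3c_2(F_Y)\right).\]
By Noether's formula, the last factor equals $36\chi(\OO_F)-K_{F_Y}^2$, which is at least $27\chi(\OO_F)$. Thus $c_2(Y)\cdot K_Y\ge18\chi(\OO_F)(g-1)$, and the result follows from Proposition \ref{chi}.
\end{proof}

\subsection{Lower Bounds from the Cohomology of the Fiber}

\begin{lem}\label{lower}
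We have
\[2h^{2,0}(X)+h^{1,1}(X)\ge4q(F)(g-1)+2\qquad\text{and}\qquad h^{3,0}(X)\ge p_g(F)(g-1).\]
If $p_g(F)=0$, then $h^{3,0}(X)=0$. If $p_g(F)=q(F)=0$, then $h^{2,0}(X)=0$.
\end{lem}

\begin{proof}
Let $\mathbb V$ be the restriction of $R^1f_*\QQ$ to $B^\circ$, which is a local system of rank $2q(F)$. The Leray spectral sequence of $f$ degenerates, and the graded pieces of $H^2(X,\QQ)$ are $H^2(B,\QQ)$, $H^1(B,j_*\mathbb V)$ and $H^0(B,R^2f_*\QQ)$ \cite[Section 15]{Zuc79}. The first and the last are non-zero. All stalks of $j_*\mathbb V$ have dimension at most $2q(F)$, so
\[\dim H^1(B,j_*\mathbb V)\ge-\chi(B,j_*\mathbb V)\ge2q(F)(2g-2).\]
This proves the first inequality.

The vector bundle $f_*\omega_{X/B}$ has rank $p_g(F)$ and non-negative degree \cite{Fuj78}, and we have $h^{3,0}(X)=h^0(B,\omega_B\otimes f_*\omega_{X/B})$. The statements about $h^{3,0}(X)$ follow by Riemann--Roch. The last statement follows from the exact sequence $0\to\Omega^1_F\to\Omega^2_X|_F\to\omega_F\to0$.
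\end{proof}

The next estimate uses the semi-negativity of kernels of Kodaira--Spencer maps, as in \cite{Zuo00}.

\begin{lem}\label{h21}
We have $h^{2,1}(X)\ge(q(F)+1)(g-1)$.
\end{lem}

\begin{proof}
Put $\Sigma=B\smallsetminus B^\circ$. By blowing up $X$ over $\Sigma$, we obtain $f'\colon X'\to B$ such that $\Delta=f'^{-1}(\Sigma)_{\mathrm{red}}$ has simple normal crossings. For $r+s=2$, the sheaves
\[\mathcal E^{r,s}\coloneqq R^sf'_*\Omega^r_{X'/B}(\log\Delta)\]
are vector bundles. They are the graded pieces, for the Hodge filtration, of the extension of the Gauss--Manin connection whose residues have eigenvalues in $[0,1)$ \cite{Ste77}. The Higgs field $\theta\colon\mathcal E^{1,1}\to\mathcal E^{0,2}\otimes\Omega^1_B(\log\Sigma)$ is a connecting map for the sequence
\[0\to f'^*\Omega^1_B(\log\Sigma)\to\Omega^1_{X'}(\log\Delta)\to\Omega^1_{X'/B}(\log\Delta)\to0.\]

Let $\mathcal N$ be the image of the natural map $R^1f_*\Omega^1_X\to\mathcal E^{1,1}$. This map factors through $R^1f'_*\Omega^1_{X'}(\log\Delta)$, so $\theta(\mathcal N)=0$. Over $B^\circ$ the sheaf $\mathcal N$ is the whole kernel of $\theta$. Using \eqref{bmy}, we find
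\[\operatorname{rk}\mathcal N\ge h^{1,1}(F)-p_g(F)\ge q(F)+1.\]

Give $\bigoplus\mathcal E^{r,s}$ the parabolic structure whose weights are the eigenvalues of the residues. It is then a polystable parabolic Higgs bundle of parabolic degree zero \cite{Sim90}. Since the weights are non-negative, every $\theta$-invariant subsheaf has non-positive degree. In particular $\deg\mathcal N\le0$.

Because $B$ is a curve, the group $H^1(B,R^1f_*\Omega^1_X)$ injects into $H^2(X,\Omega^1_X)$ and surjects onto $H^1(B,\mathcal N)$. By Hodge symmetry and Riemann--Roch,
\[h^{2,1}(X)\ge h^1(B,\mathcal N)\ge(g-1)\operatorname{rk}\mathcal N-\deg\mathcal N\ge(q(F)+1)(g-1).\qedhere\]
\end{proof}

\section{The Three Inequalities}\label{proofsection}

\begin{thm}\label{ineq}
The Hodge numbers of every smooth complex projective threefold satisfy
\begin{align}
h^{2,0}&\le h^{1,1}-1+h^{3,0}+h^{1,0},\tag{I}\label{I}\\
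h^{2,0}&\le h^{1,1}-1+\tfrac43h^{3,0},\tag{II}\label{II}\\
h^{2,0}&\le h^{1,1}-1+h^{3,0}+\tfrac12\left(h^{2,1}-h^{1,0}\right).\tag{III}\label{III}
\end{align}
\end{thm}

\begin{proof}
For a threefold $X$, write
\[a=h^{2,0},\qquad b=h^{1,1},\qquad p=h^{3,0},\qquad c=h^{2,1}-h^{1,0}.\]
Since $c\ge0$, all three inequalities hold whenever
\begin{equation}\label{strong}
a\le b-1+p.
\end{equation}

If $X$ is uniruled, then \eqref{strong} holds by Corollary \ref{uniruled}. So assume that $X$ is not uniruled. Then \eqref{I} follows from Proposition \ref{chi}. If the Albanese image is not a curve of genus at least two, then Proposition \ref{chi} and Lemma \ref{cdf} give $a\le p-1+\frac34b$, and again \eqref{strong} holds.

It remains to prove \eqref{II} and \eqref{III} when the Albanese map is a fibration $f\colon X\to B$ over a curve of genus $g\ge2$, with general fiber $F$. In this case $b\ge2$. Put $\gamma=g-1$. Proposition \ref{refined} and Lemmas \ref{lower} and \ref{h21} read
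\begin{align}
a&\le p+\left(1-\tfrac34\chi(\OO_F)\right)\gamma+\tfrac1{12}b,\label{A}\\
4q(F)\gamma&\le2a+b-2,\label{B}\\
p_g(F)\gamma&\le p,\label{C}\\
q(F)\gamma&\le c+1.\label{D}
\end{align}
Since $\chi(\OO_F)\ge0$, one of the following four cases occurs.

\smallskip
\emph{Case 1: $\chi(\OO_F)\ge2$.} Then \eqref{A} gives $a\le p+\frac1{12}b$, which implies \eqref{strong}.

\smallskip
\emph{Case 2: $p_g(F)=0$.} By Lemma \ref{lower} we have $p=0$, and if $q(F)=0$ then also $a=0$. If $q(F)\ge1$, then \eqref{A} and \eqref{B} give
\[a\le\gamma+\tfrac1{12}b\le\tfrac14(2a+b-2)+\tfrac1{12}b,\]
so that $a\le\frac23b-1$. In both situations \eqref{strong} holds.

\smallskip
\emph{Case 3: $\chi(\OO_F)=1$ and $p_g(F)\ge1$.} Then $q(F)=p_g(F)\ge1$, so \eqref{C} and \eqref{D} give $\gamma\le p$ and $\gamma\le c+1$. By \eqref{A} we have $a\le p+\frac14\gamma+\frac1{12}b$. Hence
\[a\le\tfrac54p+\tfrac1{12}b\qquad\text{and}\qquad a\le p+\tfrac14c+\tfrac14+\tfrac1{12}b.\]
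As $b\ge2$, these imply \eqref{II} and \eqref{III}.

\smallskip
\emph{Case 4: $\chi(\OO_F)=0$ and $p_g(F)\ge1$.} Then $q(F)=p_g(F)+1\ge2$. From \eqref{A} and \eqref{B} we get
\[a\le p+\tfrac18(2a+b-2)+\tfrac1{12}b,\qquad\text{that is,}\qquad a\le\tfrac43p+\tfrac5{18}b-\tfrac13.\]
This implies \eqref{II}. From \eqref{A} and \eqref{D} we get $a\le p+\frac12c+\frac12+\frac1{12}b$, which implies \eqref{III} because $b\ge2$.
\end{proof}

\section{The Inequalities are Optimal}\label{optimal}

We now compare Theorem \ref{ineq} with the families of Section \ref{construction}. Write $(q,a,\beta,p,c)$ for the coordinates on $\RR^5$, so that $\beta$ corresponds to $h^{1,1}-1$. In these coordinates \eqref{I}, \eqref{II} and \eqref{III} become the homogeneous inequalities
\[a\le\beta+p+q,\qquad a\le\beta+\tfrac43p,\qquad a\le\beta+p+\tfrac12c.\]

\subsection{Kuga's Threefolds are Extremal}

\begin{thm}\label{edge}
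The convex set $\mathcal P$ has dimension five, and each of \eqref{I} and \eqref{II} cuts out a facet of $\mathcal P$. The ray through the asymptotic direction $r_3=(1,4,0,3,2)$ of Kuga's threefolds is an edge of $\mathcal P$. None of \eqref{I}, \eqref{II}, \eqref{III} follows from the other two and the Lefschetz conditions.
\end{thm}

\begin{proof}
By Section \ref{construction}, the set $\mathcal P$ contains the cone spanned by $e_1,e_3,e_5,r_1,r_2,r_3$, and these vectors span $\RR^5$. Equality holds in \eqref{I} on the four independent vectors $r_1,r_2,r_3,e_5$. Equality holds in \eqref{II} on the four independent vectors $r_1,r_3,e_1,e_5$. So both inequalities define facets.

Consider the face of $\mathcal P$ on which $\beta=0$ and equality holds in \eqref{I}, \eqref{II} and \eqref{III}. These four equations give $a=4q$, $p=3q$ and $c=2q$. Hence this face is exactly $\RR_{\ge0}\,r_3$.

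Finally, each of the vectors $(0,4,0,3,2)$, $(1,1,0,0,2)$ and $(1,4,0,3,0)$ violates exactly one of the three inequalities, namely \eqref{I}, \eqref{II} and \eqref{III} respectively.
\end{proof}

Viehweg and Zuo \cite{VZ04} characterized Shimura families, among families of abelian varieties over curves, by equality in the Arakelov inequality. In Theorem \ref{edge} the comparison is with all threefolds, and no fibration is assumed.

\subsection{The Complete List of Inequalities without $h^{2,1}$}

\begin{thm}\label{complete}
The closed convex hull of the vectors $(h^{1,0},h^{2,0},h^{1,1}-1,h^{3,0})$ of all smooth complex projective threefolds is the cone
\[\mathcal C=\left\{(q,a,\beta,p)\in\RR_{\ge0}^4\ \middle|\ a\le\beta+p+q\ \text{ and }\ a\le\beta+\tfrac43p\right\}.\]
Equivalently, an affine-linear inequality in $h^{1,0}$, $h^{2,0}$, $h^{1,1}$ and $h^{3,0}$ holds for all such threefolds if and only if it is a consequence of \eqref{I}, \eqref{II} and the Lefschetz conditions.
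\end{thm}

\begin{proof}
By Theorem \ref{ineq}, the closed convex hull is contained in $\mathcal C$. By Section \ref{construction}, it contains the origin and the rays through the four standard basis vectors, the last of which comes from hypersurfaces in $\PP^4$. It also contains the rays through
\[\bar r_1=(0,1,1,0),\qquad\bar r_2=(0,1,0,1),\qquad\bar r_3=(1,4,0,3).\]
It suffices to show that these seven vectors span $\mathcal C$ as a cone. Let $(q,a,\beta,p)\in\mathcal C$. In each of three ranges we subtract a non-negative combination of the $\bar r_i$ and are left with a vector whose entries are non-negative.

If $a\le\beta$, we subtract $a\bar r_1$. If $\beta\le a\le\beta+p$, we subtract $\beta\bar r_1+(a-\beta)\bar r_2$. In the remaining case, put $t=a-\beta-p>0$. The two inequalities defining $\mathcal C$ say that $t\le q$ and $3t\le p$, and we have
\[(q,a,\beta,p)=\beta\,\bar r_1+(p-3t)\,\bar r_2+t\,\bar r_3+(q-t,0,0,0).\qedhere\]
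\end{proof}

What is left of the linear problem in dimension three is to find the optimal lower bounds for $h^{2,1}$. Indeed, since $e_5$ is an asymptotic direction, there is no universal linear upper bound for $h^{2,1}$ in terms of the other Hodge numbers. The families of Section \ref{construction} all satisfy
\[a\le\beta+2c\qquad\text{and}\qquad a\le\beta+c+2q.\]
We do not know whether these two inequalities hold for every threefold.

\begin{thebibliography}{BHPV04}

\bibitem[BHPV04]{BHPV} W. Barth, K. Hulek, C. Peters and A. Van de Ven, \emph{Compact complex surfaces}, 2nd ed., Springer, 2004.

\bibitem[Cat91]{Cat91} F. Catanese, \emph{Moduli and classification of irregular Kaehler manifolds (and algebraic varieties) with Albanese general type fibrations}, Invent. Math. \textbf{104} (1991).

\bibitem[CH11]{CH11} J. A. Chen and C. D. Hacon, \emph{Factoring 3-fold flips and divisorial contractions to curves}, J. Reine Angew. Math. \textbf{657} (2011).

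\bibitem[CL01]{CL01} M.-C. Chang and A. F. Lopez, \emph{A linear bound on the Euler number of threefolds of Calabi--Yau and of general type}, Manuscripta Math. \textbf{105} (2001).

\bibitem[CT18]{CT18} P. Cascini and L. Tasin, \emph{On the Chern numbers of a smooth threefold}, Trans. Amer. Math. Soc. \textbf{370} (2018).

\bibitem[CZ14]{CZ14} P. Cascini and D.-Q. Zhang, \emph{Effective finite generation for adjoint rings}, Ann. Inst. Fourier \textbf{64} (2014).

\bibitem[Fla16]{Fla} L. Flapan, \emph{Some explicit elliptic modular surfaces}, arXiv preprint, 2016.

\bibitem[Fuj78]{Fuj78} T. Fujita, \emph{On K\"ahler fiber spaces over curves}, J. Math. Soc. Japan \textbf{30} (1978).

\bibitem[GHS03]{GHS03} T. Graber, J. Harris and J. Starr, \emph{Families of rationally connected varieties}, J. Amer. Math. Soc. \textbf{16} (2003).

\bibitem[Kaw82]{Kaw82} Y. Kawamata, \emph{Kodaira dimension of algebraic fiber spaces over curves}, Invent. Math. \textbf{66} (1982).

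\bibitem[Kaw92]{Kaw92} Y. Kawamata, \emph{Abundance theorem for minimal threefolds}, Invent. Math. \textbf{108} (1992).

\bibitem[KM98]{KM98} J. Koll\'ar and S. Mori, \emph{Birational geometry of algebraic varieties}, Cambridge Univ. Press, 1998.

\bibitem[Kol96]{Kol96} J. Koll\'ar, \emph{Rational curves on algebraic varieties}, Springer, 1996.

\bibitem[KS13]{KS13} D. Kotschick and S. Schreieder, \emph{The Hodge ring of K\"ahler manifolds}, Compos. Math. \textbf{149} (2013).

\bibitem[KuS65]{KuS65} M. Kuga and G. Shimura, \emph{On the zeta function of a fibre variety whose fibres are abelian varieties}, Ann. of Math. \textbf{82} (1965).

\bibitem[Lin17]{Lin} H.-Y. Lin, \emph{Algebraic approximations of compact K\"ahler threefolds}, arXiv:1710.01083.

\bibitem[LP10]{LP10} R. Lazarsfeld and M. Popa, \emph{Derivative complex, BGG correspondence, and numerical inequalities for compact K\"ahler manifolds}, Invent. Math. \textbf{182} (2010).

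\bibitem[Miy87]{Miy87} Y. Miyaoka, \emph{The Chern classes and Kodaira dimension of a minimal variety}, in: Algebraic geometry, Sendai 1985, Adv. Stud. Pure Math. \textbf{10}, 1987.

\bibitem[MP08]{MP08} S. Mori and Yu. Prokhorov, \emph{On $\QQ$-conic bundles}, Publ. Res. Inst. Math. Sci. \textbf{44} (2008).

\bibitem[Ohn92]{Ohn92} K. Ohno, \emph{Some inequalities for minimal fibrations of surfaces of general type over curves}, J. Math. Soc. Japan \textbf{44} (1992).

\bibitem[PS19]{PS19} M. Paulsen and S. Schreieder, \emph{The construction problem for Hodge numbers modulo an integer}, Algebra Number Theory \textbf{13} (2019).

\bibitem[Rei87]{Rei87} M. Reid, \emph{Young person's guide to canonical singularities}, in: Algebraic geometry, Bowdoin 1985, Proc. Sympos. Pure Math. \textbf{46}, 1987.

\bibitem[RU15]{RU15} X. Roulleau and G. Urz\'ua, \emph{Chern slopes of simply connected complex surfaces of general type are dense in $[2,3]$}, Ann. of Math. \textbf{182} (2015).

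\bibitem[Sch15]{Sch15} S. Schreieder, \emph{On the construction problem for Hodge numbers}, Geom. Topol. \textbf{19} (2015); arXiv:1301.0478.

\bibitem[Shi72]{Shi72} T. Shioda, \emph{On elliptic modular surfaces}, J. Math. Soc. Japan \textbf{24} (1972).

\bibitem[Sim90]{Sim90} C. Simpson, \emph{Harmonic bundles on noncompact curves}, J. Amer. Math. Soc. \textbf{3} (1990).

\bibitem[Sim04]{Sim04} C. Simpson, \emph{The construction problem in K\"ahler geometry}, in: Different faces of geometry, Kluwer/Plenum, 2004.

\bibitem[Ste77]{Ste77} J. Steenbrink, \emph{Mixed Hodge structure on the vanishing cohomology}, in: Real and complex singularities, Oslo 1976, Sijthoff and Noordhoff, 1977.

\bibitem[Uen75]{Uen75} K. Ueno, \emph{Classification theory of algebraic varieties and compact complex spaces}, Lecture Notes in Math. \textbf{439}, Springer, 1975.

\bibitem[VZ04]{VZ04} E. Viehweg and K. Zuo, \emph{A characterization of certain Shimura curves in the moduli stack of abelian varieties}, J. Differential Geom. \textbf{66} (2004).

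\bibitem[Zuc79]{Zuc79} S. Zucker, \emph{Hodge theory with degenerating coefficients: $L_2$ cohomology in the Poincar\'e metric}, Ann. of Math. \textbf{109} (1979).

\bibitem[Zuo00]{Zuo00} K. Zuo, \emph{On the negativity of kernels of Kodaira--Spencer maps on Hodge bundles and applications}, Asian J. Math. \textbf{4} (2000).

\end{thebibliography}

\end{document}
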